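\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newenvironment{proof}{\noindent{\it Proof. }}{\hfill$\square$\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\dist}{dist}

\title{Conformal dimension and embeddings of\\ relatively hyperbolic groups in real hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize {\bf Abstract:} We prove that the conformal dimension of the boundary is monotone under coarse embeddings of hyperbolic groups, and we extend this to groups hyperbolic relative to virtually nilpotent subgroups. We also prove Assouad's embedding theorem with a sharp target dimension.

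It follows that the least $n$ for which such a group embeds coarsely in $\HH^n$ lies between $Q+1$ and $\max\{Q,2\nu\}+2$, where $Q$ and $\nu$ are the conformal and the Nagata dimension of the boundary. This determines $n$ whenever $Q>2\nu$ is not an integer.\par}

\section{Introduction}

Relatively hyperbolic groups are modelled on geometrically finite groups of isometries of $\HH^n$. Those closest to the model have virtually nilpotent parabolic subgroups. They include hyperbolic groups, lattices of rank one and limit groups.

Let $\Gamma$ be a finitely generated group with a finite, possibly empty, family of infinite finitely generated subgroups. Glue a horoball to a Cayley graph of $\Gamma$ along each left coset of each of these subgroups. The result is \emph{Bowditch's space} $X$, and $\Gamma$ is \emph{hyperbolic relative} to the family if $X$ is Gromov hyperbolic \cite{Bow,GM}. We write $\partial\Gamma$ for the boundary of $X$ with a visual metric. We say that $\Gamma$ \emph{has nilpotent cusps} if, in addition, the subgroups in the family are virtually nilpotent and $\Gamma$ is not. The empty family gives the non-elementary hyperbolic groups.

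F.~Dahmani and A.~Yaman \cite{DY} proved that the parabolic subgroups are virtually nilpotent exactly when $X$ has bounded geometry. By the theorem of M.~Bonk and O.~Schramm \cite{BS}, the space $X$ then embeds quasi-isometrically in some $\HH^n$, and so $\Gamma$ embeds coarsely in $\HH^n$. We ask which $n$ can occur.

The answer involves two invariants of $\partial\Gamma$, recalled in Section 2. The \emph{conformal dimension} $\Cdim\partial\Gamma$ is the infimum of the Assouad dimensions of the metrics quasisymmetric to a visual metric. The \emph{Nagata dimension} $\dim_N\partial\Gamma$ is a linearly controlled covering dimension. It is at most $\Cdim\partial\Gamma$ \cite{LS,LR}, and for a hyperbolic group it is the topological dimension of the boundary \cite{BL}.

\begin{theo}\label{main}
Let $\Gamma$ be a group with nilpotent cusps, let $Q=\Cdim\partial\Gamma$ and $\nu=\dim_N\partial\Gamma$, and let $n\geq2$.
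\begin{enumerate}
\item[(i)] If $\Gamma$ embeds coarsely in $\HH^n$, then $n-1\geq Q$.
\item[(ii)] If $n-1>Q$ and $n-1>2\nu$, then Bowditch's space embeds quasi-isometrically in $\HH^n$. In particular $\Gamma$ embeds coarsely in $\HH^n$.
\end{enumerate}
\end{theo}

The least such $n$ therefore always lies between $Q+1$ and $2Q+2$. If $Q\geq2\nu$, it equals $\lceil Q\rceil+1$ when $Q$ is not an integer, and it is $Q+1$ or $Q+2$ otherwise. If $Q<2\nu$, we obtain only the two bounds.

For example, let $\Gamma$ be the graph product of copies of $\mathbb Z/m$ over a cycle of length $k$, with $k\geq5$ and $m\geq3$. Then $\nu=1$, and $Q=1+\log(m-1)/\operatorname{arccosh}(k/2-1)$ by M.~Bourdon's computation \cite{Bou}. This is never an integer, so the least $n$ is $\lceil Q\rceil+1$ as soon as $Q>2$.

\medskip

Each half of Theorem \ref{main} comes from a more general statement. A map from $\Gamma$ to a metric space is \emph{regular} if it is Lipschitz and, for each $R$, the preimages of the balls of radius $R$ have bounded cardinality. Coarse embeddings are regular. A hyperbolic space is \emph{visual} if all its points lie within bounded distance of geodesic rays issuing from a fixed base point.

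\begin{theo}\label{mono}
Let $\Gamma$ be a group with nilpotent cusps. Let $Y$ be a proper, geodesic, visual hyperbolic space whose boundary is doubling and uniformly perfect. If there is a regular map $\Gamma\to Y$, then
$$\Cdim\partial\Gamma\leq\max\{1,\Cdim\partial Y\}.$$
\end{theo}

The maximum with $1$ is needed because a free group embeds in a tree and has a relatively hyperbolic structure whose boundary is a circle.

\begin{coro}\label{cor}
(a) Let $\Gamma$ and $\Gamma'$ have nilpotent cusps, and suppose that $\Gamma$ embeds coarsely in $\Gamma'$, for instance as a subgroup. Then $\Cdim\partial\Gamma\leq\max\{1,\Cdim\partial\Gamma'\}$. For hyperbolic groups with their Gromov boundaries, $\Cdim\partial\Gamma\leq\Cdim\partial\Gamma'$.

(b) If a non-elementary hyperbolic group $\Gamma$ acts properly by isometries on $\HH^n$ with critical exponent $\delta$, then $\Cdim\partial\Gamma\leq\max\{1,\delta\}$.
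\end{coro}

Monotonicity under quasi-isometric embeddings of hyperbolic groups is classical, since these induce quasisymmetric embeddings of the boundaries. A coarse embedding need not induce any map of boundaries. To our knowledge, monotonicity was open even for hyperbolic subgroups of hyperbolic groups.

The closest earlier results are the following. P.~Pansu \cite{P} proved the inequality for hyperbolic groups with the critical exponent of the first $\ell^p$-cohomology of $\Gamma$ on the left. That exponent can be strictly smaller than the conformal dimension \cite{BK}. D.~Hume, J.~Mackay and R.~Tessera \cite{HMT1,HMT2} extended the separation profile of \cite{BST} to Poincar\'e profiles, and obtained monotonicity when the source is a symmetric space of rank one or one of Bourdon's buildings. Further cases are treated in \cite{HM}.

\medskip

The second half of Theorem \ref{main} is a statement about metric spaces. We write $\dim_A$ for the Assouad dimension.

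\begin{theo}\label{assouad}
Let $(Z,d)$ be a metric space, let $0<\alpha<1$, and let $N$ be an integer such that
$$N>\frac{\dim_AZ}{\alpha}\qquad\text{and}\qquad N>2\dim_NZ.$$
Then $(Z,d^\alpha)$ has a bi-Lipschitz embedding in $\R^N$.
\end{theo}

The first condition is necessary up to the case of equality, since $\dim_AZ/\alpha$ is the Assouad dimension of $(Z,d^\alpha)$. The second cannot be weakened, since the $\nu$-skeleton of the $(2\nu+2)$-simplex has no topological embedding in $\R^{2\nu}$. P.~Assouad \cite{A} proved that an embedding exists for some $N$. A.~Naor and O.~Neiman \cite{NN} showed that $N$ can be taken of the order of the logarithm of the doubling constant. The sharp dimension was known for ultrametric spaces \cite{LM}.

\medskip

To prove Theorem \ref{assouad} we alternate two operations along a sequence of scales. A random perturbation makes the map almost injective, and a general position argument removes the remaining collisions. This division follows the thick embeddings of simplicial complexes of M.~Gromov and L.~Guth \cite{GG}. The Lov\'asz local lemma was used for Assouad's theorem in \cite{NN}, and our moment estimate imitates those for local times of Gaussian fields \cite{Pi}.

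To prove Theorem \ref{mono} we pull back a $p$-summable weight from $Y$ and use that boundary points have zero capacity, as in \cite{BeS,P}. The new observation is that every curve in $\partial\Gamma$ lies under a binary tree in $\Gamma$, and that a regular map cannot send all the leaves of such a tree close to a single boundary point. The weight thus gives definite length to all curves of definite size at once. This bounds their combinatorial modulus, and hence the conformal dimension. In the cusps we use polynomial growth instead.

\section{Preliminaries}

We write $a\lesssim b$ for $a\leq Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$. Balls are open, and $kB$ has the same centre as $B$ and $k$ times its radius. An \emph{$s$-net} is a maximal subset whose points are at mutual distance at least $s$.

The Assouad dimension of $Z$ is the infimum of the $q$ for which there is $C$ such that every $r$-separated subset of a ball of radius $R\geq r$ has at most $C(R/r)^q$ points. The space is \emph{doubling} if $\dim_AZ<\infty$. For compact, doubling, uniformly perfect spaces, $\Cdim$ is the usual Ahlfors regular conformal dimension \cite[Theorem 14.16]{H}.

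The Nagata dimension is the least $\nu$ for which there is $c$ with the following property. For every $s>0$, the space has a cover by sets of diameter at most $cs$ such that each set of diameter at most $s$ meets at most $\nu+1$ of them. It is a quasisymmetry invariant \cite{LS}.

\medskip

For a compact metric space $W$ of diameter at most $1$, the cone $\Con(W)$ is $W\times(0,1]$ with the distance
$$2\log\frac{d(w,w')+\max\{t,t'\}}{\sqrt{tt'}}.$$
If $W\subset\R^N$, this differs by a bounded amount from the distance of the upper half-space $\HH^{N+1}$. The next statement combines \cite[Theorems 7.4 and 8.2]{BS} with the fact that quasisymmetries of uniformly perfect spaces are power quasisymmetries \cite[Theorem 11.3]{H}.

\begin{theo}[M.~Bonk, O.~Schramm]\label{cone}
Let $Y$ be a proper, geodesic, visual hyperbolic space with uniformly perfect boundary. If $W$ is quasisymmetric to $\partial Y$, then $Y$ is quasi-isometric to $\Con(W)$.
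\end{theo}

We now recall combinatorial moduli. Let $Z$ be compact, doubling and of diameter at most $1$. Fix $p>1$ and $A\geq1$. A \emph{chain} in an $s$-net $\mathcal N$ is a finite sequence in $\mathcal N$ whose steps have length at most $As$. It \emph{crosses} a ball $B$ if it meets both $B$ and $Z\setminus2B$. For a family $\mathcal F$ of chains, put
$$\Mod(\mathcal F)=\inf\Big\{\sum_{y\in\mathcal N}w(y)^p\ :\ w\geq0,\ \ \sum_{y\in\gamma}w(y)\geq1\text{ for all }\gamma\in\mathcal F\Big\},$$
where each point of $\gamma$ is counted once. Taking maxima of weights shows that $\Mod$ is subadditive.

Let $\Mod(B,\mathcal N)$ be the modulus of the chains crossing $B=B(z,r)$. If $As\leq r$, each such chain has a subchain which crosses $B$ and stays in $3B$. In that case it suffices to consider chains in $3B$ and weights supported in $3B$. Finally, set
$$\mu(u)=\sup\{\Mod(B(z,r),\mathcal N)\ :\ z\in Z,\ 0<r\leq1,\ \mathcal N\text{ a $ur$-net}\}.$$
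Since $Z$ is doubling, $\mu$ is bounded on compact subsets of $(0,1]$. We use one half of the characterisation of conformal dimension as a critical exponent. It was also obtained by S.~Keith and B.~Kleiner, and \cite{Mu} gives another account.

\begin{theo}[M.~Carrasco Piaggio \cite{C}]\label{carrasco}
Suppose that $Z$ is also uniformly perfect. If for every $A$ one has $\mu(u)\to0$ as $u\to0$, then $\Cdim Z\leq p$.
\end{theo}

\begin{lemma}\label{transfer}
Let $\mathcal F$ be a family of chains in an $s$-net. Let $B_i$ be finitely many balls of radii $r_i\in[As,1]$, such that no point lies in more than $m$ of the $3B_i$. Let $\rho_i\geq0$ be such that, for each $\gamma\in\mathcal F$, the sum of the $\rho_i$ over the balls crossed by $\gamma$ is at least $1$. Then
$$\Mod(\mathcal F)\leq m^{p-1}\sum_i\rho_i^p\,\mu(s/r_i).$$
\end{lemma}

\begin{proof}
Let $w_i$ be an optimal weight for the chains crossing $B_i$, supported in $3B_i$. Then $w=\sum\rho_iw_i$ is admissible for $\mathcal F$, and $w^p\leq m^{p-1}\sum\rho_i^pw_i^p$.
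\end{proof}

It remains to fix coordinates on Bowditch's space $X$ for a group $\Gamma$ with nilpotent cusps. The horoball over a coset of a parabolic subgroup $P$ is the product of a Cayley graph of $P$ with $[1,\infty)$. The strip over each edge carries the metric of $[0,1]\times[1,\infty)$ in the upper half-plane. Sufficiently deep sub-horoballs are convex \cite[Lemma 3.26]{GM}, so within one horoball
\begin{equation}\label{horo}
d_X\big((g,y),(g',y')\big)=2\log\frac{\max\{d_P(g,g'),y,y'\}}{\sqrt{yy'}}+O(1).
\end{equation}
By H.~Bass's theorem \cite{Bas}, the ball of radius $R\geq1$ in $P$ has $\asymp R^a$ elements, where $a$ is the \emph{degree} of $P$.

Let $Z=\partial\Gamma$, with a metric $d\asymp e^{-\eps(\cdot|\cdot)_o}$ of diameter at most $1$, where $o=1\in\Gamma$. Since $X$ has bounded geometry \cite{DY}, the space $Z$ is doubling (see \cite[Theorem 9.2]{BS} and \cite{MS}).

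Every point of $X$ is uniformly close to the centre of an ideal triangle. Outside the horoballs this follows from cocompactness. For a point $(g,y)$ of a horoball, take two translates of a geodesic issuing from the parabolic point, one leaving the horoball near $g$ and the other at $d_P$-distance about $y$ from $g$. It follows that $X$ is visual and $Z$ is uniformly perfect.

For $z\in Z$ and $0<r\leq1$, let $x(z,r)$ be the point at distance $\eps^{-1}\log(1/r)$ from $o$ on a chosen ray to $z$. Approximation by trees gives
\begin{equation}\label{dist}
d_X\big(x(z,r),x(z',r')\big)=\frac2\eps\log\frac{\max\{d(z,z'),r,r'\}}{\sqrt{rr'}}+O(1).
\end{equation}
Put $\depth(z,r)=d_X(x(z,r),\Gamma)$. For a horoball $H$ with parabolic point $\xi_H$, put
$$h_H=e^{-\eps d_X(o,H)},\qquad b_H(z,r)=\frac{h_H\,r}{\max\{d(z,\xi_H),r\}^2}.$$
Up to a bounded error, the signed distance from $x$ to the horosphere of $H$ is a Busemann function at $\xi_H$. It therefore equals $2(x|\xi_H)_o-d_X(o,x)-d_X(o,H)+O(1)$. This means that
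\begin{equation}\label{bus}
b_H(z,r)\asymp
\begin{cases}
e^{\eps\depth(z,r)}&\text{if }x(z,r)\in H,\\
e^{-\eps d_X(x(z,r),H)}&\text{otherwise.}
\end{cases}
\end{equation}
In particular, $\depth(z,r)=O(1)$ if $b_H(z,r)\lesssim1$ for all $H$, and also if $b_H(z,r)=1$ for some $H$.

\section{Assouad dimension for spaces and embeddings for snowflakes}

In this section we prove Theorem \ref{assouad}. Fix $q$ with $\dim_AZ<q<\alpha N$, and let $\nu=\dim_NZ$. Implied constants depend only on $\alpha,N,q$ and the constants $C,c$ in the definitions of the two dimensions. These data pass to subsets and are unchanged by rescaling.

It is enough to embed finite spaces with bi-Lipschitz constants depending only on the data. Indeed, a doubling space is separable, so a diagonal argument then embeds a dense subset, and the embedding extends by continuity. We assume from now on that $Z$ is finite.

Say that $G:Z\to\R^N$ has \emph{multiplicity at most $K$ at scale $s$} if the preimage of every ball of radius $s^\alpha$ is covered by at most $K$ balls of radius $s$. The first lemma reduces an exponential multiplicity to a linear one.

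\begin{lemma}\label{spread}
There is a constant $C_1$ with the following property. Let $n\geq1$ be an integer, and let $G$ be $s^{\alpha-1}$-Lipschitz with multiplicity at most $2^{n(\alpha N-q)}$ at scale $s$. Put $s'=2^{-n}s$. Then there is a $C_1(s')^{\alpha-1}$-Lipschitz map $G'$ with $|G'-G|\leq C_1s^\alpha$ and with multiplicity at most $C_1n$ at scale $s'$.
\end{lemma}

\begin{proof}
Rescaling $Z$ and $\R^N$, we may assume $s=1$. For $0\leq k\leq n$ choose a $2^{-k-2}$-net $\mathcal N_k$. For $z\in\mathcal N_k$, let $\varphi_{k,z}:Z\to[0,1]$ be $2^{k+2}$-Lipschitz, equal to $1$ on $B(z,2^{-k-2})$ and to $0$ outside $B(z,2^{-k-1})$. Let the $\zeta_{k,z}$ be independent and uniformly distributed in $[0,1]^N$, and set
$$G'=G+\sum_{k=0}^n\ \sum_{z\in\mathcal N_k}2^{-\alpha k}\varphi_{k,z}\,\zeta_{k,z}.$$
For each $k$ the supports have bounded overlap. So for every outcome $|G'-G|\leq R$ with $R\lesssim1$, and $G'$ has Lipschitz constant $\lesssim2^{(1-\alpha)n}$.

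Let $\mathcal M$ be a $2^{-n}$-net, and tile $\R^N$ by cubes of side $2^{-\alpha n}$. For a cube $I$, let $T_I$ be the number of $x\in\mathcal M$ with $G'(x)\in I$. Only points of
$$\mathcal M_I=\{x\in\mathcal M:\dist(G(x),I)\leq R\}$$
can contribute. By hypothesis, $|\mathcal M_I|\lesssim2^{n(\alpha N-q)}2^{nq}=2^{n\alpha N}$.

Let $x_1,\dots,x_m$ be distinct points of $\mathcal M_I$. Let $k_i$ be the least $k\geq0$ such that $d(x_i,x_j)\geq2^{-k}$ for all $j<i$. Then $k_i\leq n$. Choose $z_i\in\mathcal N_{k_i}$ with $d(z_i,x_i)<2^{-k_i-2}$. The function $\varphi_{k_i,z_i}$ equals $1$ at $x_i$ and vanishes at $x_1,\dots,x_{i-1}$. In particular the pairs $(k_i,z_i)$ are distinct.

Fix all the other variables. Then $(G'(x_i))_i$ is an affine function of $(\zeta_{k_i,z_i})_i$. Its linear part is block triangular, with diagonal blocks $2^{-\alpha k_i}\mathrm{Id}$. Hence
$$\mathbb P\big(G'(x_1),\dots,G'(x_m)\in I\big)\leq\prod_{i=1}^m2^{-\alpha N(n-k_i)}.$$
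Given $x_1,\dots,x_{i-1}$, we sum the $i$-th factor over $x_i$. The points with $k_i=0$ contribute at most $|\mathcal M_I|2^{-\alpha Nn}\lesssim1$. A point with $k_i=k\geq1$ is within $2^{1-k}$ of an earlier point, so there are $\lesssim i\,2^{q(n-k)}$ such points. As $q<\alpha N$, the whole sum is at most $C'i$ with $C'\lesssim1$.

Summing successively over $x_m,\dots,x_1$ and dividing by $m!$ gives $\mathbb E\binom{T_I}{m}\leq(C')^m$. By the binomial formula, $\mathbb E\,(1+\frac1{2C'})^{T_I}\leq2$. Therefore $\mathbb P(T_I>T)\leq2e^{-c'T}$ for all $T$, with $c'\gtrsim1$.

The variable $T_I$ depends only on those $\zeta_{k,z}$ for which $\varphi_{k,z}$ does not vanish on all of $\mathcal M_I$. If $T_I$ and $T_J$ share such a variable, then $\mathcal M_I$ and $\mathcal M_J$ are within distance $1$. Since $G$ is $1$-Lipschitz, $\dist(I,J)\lesssim1$. So each $T_I$ shares variables with at most $\Delta\lesssim2^{\alpha nN}$ others. Only finitely many $\mathcal M_I$ are non-empty.

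Choose $T\lesssim n$ such that $2e^{-c'T}\cdot e(\Delta+1)\leq1$. The Lov\'asz local lemma \cite[Corollary 5.1.2]{AS} gives an outcome with $T_I\leq T$ for all $I$.

Finally, suppose that $G'(x)$ lies in a given ball of radius $2^{-\alpha n}$. A point of $\mathcal M$ within $2^{-n}$ of $x$ is mapped into a concentric ball of radius $\lesssim2^{-\alpha n}$. That ball meets $O(1)$ cubes, so there are $\lesssim n$ such points of $\mathcal M$.
\end{proof}

The second lemma separates distant points, by an amount which is only polynomially small in the multiplicity.

\begin{lemma}\label{general}
There is a constant $C_2$ with the following property. Let $G$ be $C_1s^{\alpha-1}$-Lipschitz with multiplicity at most $K$ at scale $s$. Then there is a $C_2s^{\alpha-1}$-Lipschitz map $G'$ with $|G'-G|\leq C_2s^\alpha$ such that
$$|G'(x)-G'(y)|\geq C_2^{-1}K^{-N^2}s^\alpha\qquad\text{whenever }d(x,y)\geq C_2s.$$
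\end{lemma}

\begin{proof}
Again let $s=1$. Let $\mathcal U$ be a cover by non-empty sets as in the definition of the Nagata dimension. Normalise the functions $\max\{0,1-2\dist(\cdot,U)\}$ to a partition of unity $(\psi_U)$. These functions are $O(1)$-Lipschitz, and at most $\nu+1$ of them are non-zero at any point.

Choose $z_U\in U$. For points $v_U\in G(z_U)+[0,1]^N$ to be specified, put $G'=\sum\psi_Uv_U$. If $\psi_U(x)>0$, then both $G(z_U)$ and $v_U$ are within some $R\lesssim1$ of $G(x)$. Hence $|G'-G|\leq R$, which gives the Lipschitz bound for $d(x,y)\geq1$. For $d(x,y)<1$ that bound follows from
$$G'(x)-G'(y)=\sum_U(\psi_U(x)-\psi_U(y))(v_U-G(x)).$$

Call $U$ and $U'$ neighbours if $|G(z_U)-G(z_{U'})|\leq4R+1$. A unit ball meets $O(1)$ members of $\mathcal U$, so each $U$ has $\lesssim K$ neighbours. We choose the $v_U$ one after another. When we reach $U$, consider the affine subspaces spanned by at most $N$ of the points already chosen for neighbours of $U$. There are $\lesssim K^N$ of them, and they are proper. The $\tau$-neighbourhood of each meets a unit cube in volume $\lesssim\tau$. So for some $\tau\asymp K^{-N}$ with $\tau\leq1$, we can choose $v_U$ at distance at least $\tau$ from all of them.

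Let $d(x,y)>c+1$, so that no $\psi_U$ is non-zero at both points. If $|G(x)-G(y)|>2R+1$, then $|G'(x)-G'(y)|\geq1$. Otherwise, the sets $U$ with $\psi_U(x)+\psi_U(y)>0$ are pairwise neighbours. List their points $v_0,\dots,v_m$ in the order in which they were chosen. Since $m\leq2\nu+1\leq N$, each is at distance at least $\tau$ from the affine span of the earlier ones.

The matrix with columns $v_i-v_0$, $1\leq i\leq m$, thus has singular values $\lesssim1$ whose product is at least $\tau^m$. Its least singular value is therefore $\gtrsim\tau^N$. Now $G'(x)-G'(y)=\sum a_iv_i$ with $\sum a_i=0$ and $\sum|a_i|=2$. Hence $|G'(x)-G'(y)|\gtrsim\tau^N$.
\end{proof}

\begin{proof}{\it (of Theorem \ref{assouad})}
Rescale $Z$ to have diameter less than $1$. Let $\beta=(N^2+1)/\alpha$, and let $n$ be a large integer. Implied constants do not depend on $n$. Put
$$s_0=1,\qquad s_j'=2^{-n}s_j,\qquad s_{j+1}=n^{-\beta}s_j'.$$
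We construct maps $G_j$ satisfying the hypotheses of Lemma \ref{spread} at scale $s_j$, starting with $G_0=0$. Given $G_j$, Lemma \ref{spread} provides $G_j'$. Lemma \ref{general}, applied to $G'_j$ at scale $s_j'$ with $K=C_1n$, provides $G_{j+1}$.

The Lipschitz constant of $G_{j+1}$ is at most $C_2n^{-\beta(1-\alpha)}s_{j+1}^{\alpha-1}$. Since $|G_{j+1}-G_j'|\lesssim(s_j')^\alpha$, its multiplicity is $\lesssim n$ at scale $s'_j$, and hence $\lesssim n^{1+\beta q}$ at scale $s_{j+1}$. For large $n$ this is less than $2^{n(\alpha N-q)}$, and both hypotheses hold again.

The $G_j$ converge to a map $F$ with $|F-G_j|\lesssim s_j^\alpha$. Therefore
$$|F(x)-F(y)|\lesssim s_j^\alpha\qquad\text{if }d(x,y)\leq s_j.$$
Also $|F-G_{j+1}|\lesssim n^{-N^2-1}(s_j')^\alpha$. For large $n$ this is small compared with the separation given by Lemma \ref{general}, so
$$|F(x)-F(y)|\gtrsim n^{-N^2}(s_j')^\alpha\qquad\text{if }d(x,y)\geq C_2s_j'.$$
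Fix such an $n$, depending only on the data. For $x\neq y$, use the largest possible $j$ in the first estimate and the least possible $j$ in the second. As the scales form geometric progressions, this shows that $F$ is bi-Lipschitz for $d^\alpha$.
\end{proof}

\section{Regular maps for groups and moduli for boundaries}

Let $\Gamma$ have nilpotent cusps, and keep the notation of Section 2. Let $W$ be a compact doubling space of diameter at most $1$, and let $F:\Gamma\to\Con(W)$ be regular. We write $t(g)\in(0,1]$ for the second coordinate of $F(g)$. The aim of this section is the following statement.

\begin{prop}\label{key}
Let $p>1$ be larger than the degree of every parabolic subgroup, and suppose that $\sum_{g\in\Gamma}t(g)^p<\infty$. Then $\Cdim\partial\Gamma\leq p$.
\end{prop}

Implied constants may now depend on $X$, $Z$, $W$, $F$ and the exponents, but on no other parameter.

Let $\sigma$ be the metric $\max\{d(w,w'),|t-t'|\}$ on $W\times[0,1]$. Since $F$ is Lipschitz, for each $L$ there is $C_L$ such that
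\begin{equation}\label{lip}
\sigma(F(g),F(g'))\leq C_L\min\{t(g),t(g')\}\qquad\text{if }d_\Gamma(g,g')\leq L.
\end{equation}
We identify $W$ with $W\times\{0\}$, and for $w\in W$ we put $V(w,r)=\{g:\sigma(F(g),w)\leq r\}$. For every $q>\dim_AW$,
\begin{equation}\label{sum}
\sum_{g\in V(w,r)}t(g)^q\lesssim r^q .
\end{equation}
Indeed, take $\dim_AW<q'<q$. The elements of $V(w,r)$ with $2^{-k-1}r<t(g)\leq2^{-k}r$ are mapped into $\lesssim2^{kq'}$ sets of bounded diameter in $\Con(W)$. By regularity there are $\lesssim2^{kq'}$ such elements, and we sum over $k\geq0$.

We draw two consequences. The first is known in other forms \cite{P,HMT1}, and we include its short proof.

\begin{lemma}\label{degree}
The degree $a$ of a parabolic subgroup $P$ is at most $\max\{1,\dim_AW\}$.
\end{lemma}

\begin{proof}
Let $q>\max\{1,\dim_AW\}$, and let $P_R$ be the ball of radius $R$ about $1$ in $P$. There is $M\geq1$ such that each $V(w,2r)$ is covered by $M$ sets $V(w',r/2)$ and $M$ further elements. Let $r$ be the smallest number $2^{-k}$, $k\geq0$, such that some $V(w,r)$ contains at least $|P_R|/(4M)$ elements of $P_R$. For large $R$, the set $V(w,2r)$ then contains at most half of $P_R$.

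Put $u(g)=\max\{0,\min\{1,2-\sigma(F(g),w)/r\}\}$. Then $u=1$ on a definite proportion of $P_R$, and $u=0$ on at least half of it. An edge of the Cayley graph of $P$ along which $u$ changes has an endpoint $g\in V(w,2r)$, and by (\ref{lip}) the change is $\lesssim t(g)/r$. By (\ref{sum}), the gradient of $u$ has $\ell^q$-norm $\lesssim1$. Hence $\sum_{g\in P}|u(gh)-u(g)|^q\lesssim R^q$ for $h\in P_{2R}$. Summing over $h$ gives $|P_R|^2\lesssim|P_{2R}|R^q$, so $a\leq q$.
\end{proof}

The second consequence is that $F$ cannot collapse the leaves of a tree.

\begin{lemma}\label{tree}
For each $L\geq1$ there are $c>0$ and $\ell_0\geq1$ with the following property. Let $\ell\geq\ell_0$, and let $v_0=1,v_1,\dots,v_\ell$ be a random sequence in $\Gamma$ such that $d_\Gamma(v_j,v_{j+1})\leq L$ and $\mathbb P(v_j=g)\leq L2^{-j}$ for all $j$ and $g$. Then the set of values of $F(v_\ell)$ has $\sigma$-diameter at least $c$.
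\end{lemma}

\begin{proof}
Fix $q>\max\{1,\dim_AW\}$ and a small $c>0$. By (\ref{sum}), only finitely many $g$ have $t(g)>c$. As $v_\ell$ takes at least $2^\ell/L$ values, one of them has $t\leq c$ once $\ell\geq\ell_0(c,L)$. If the diameter is less than $c$, all the values of $v_\ell$ therefore lie in one set $V(w,2c)$.

Put $\psi(g)=\max\{\sigma(F(g),w),2c\}$ and $\omega=t/\psi$. Applying (\ref{sum}) on each dyadic range of $\psi$ gives $\|\omega\|_q^q\lesssim\log(1/c)$. By (\ref{lip}),
$$|\log\psi(v_j)-\log\psi(v_{j+1})|\leq C_L\big(\omega(v_j)+\omega(v_{j+1})\big).$$
We have $\psi(v_0)\geq t(1)$ and $\psi(v_\ell)=2c$. Also $\mathbb E\,\omega(v_j)\leq(\mathbb E\,\omega(v_j)^q)^{1/q}\leq(L2^{-j})^{1/q}\|\omega\|_q$. Summing over $j$ gives
$$\log\frac{t(1)}{2c}\lesssim C_LL^{1/q}\Big(\log\frac1c\Big)^{1/q}.$$
Since $q>1$, this fails when $c$ is small enough in terms of $L$.
\end{proof}

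We turn to moduli in $Z=\partial\Gamma$. Let $p$ be as in Proposition \ref{key}, and fix $A\geq1$. We first treat balls that correspond to points deep in a horoball.

\begin{lemma}\label{deep}
For each $\eta>0$ there are $D$ and $\lambda\in(0,1/10)$ with the following property. If $B=B(z_0,r_0)$ has $\depth(z_0,r_0)\geq D$, and $\mathcal N$ is an $s$-net with $As\leq\lambda r_0$, then
$$\Mod(B,\mathcal N)\leq\eta\,\mu\big(s/(\lambda r_0)\big).$$
\end{lemma}

\begin{proof}
Let $\tau$ be large, and put $\lambda=e^{-\eps\tau}$ and $D=2\tau$. Let $(z_i)_{i\geq1}$ be a $\lambda r_0$-net of $3B$. The balls $B_i=B(z_i,\lambda r_0)$ cover $3B$, and the $3B_i$ have bounded overlap. By (\ref{dist}), the points $x_i=x(z_i,\lambda r_0)$ are at distance $\tau+O(1)$ from $x_0=x(z_0,r_0)$, and a set of bounded diameter in $X$ contains $O(1)$ of them. They all lie in the horoball of $x_0$. Let $P$ be the corresponding parabolic subgroup and $a$ its degree.

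Write $x_i=(g_i,y_i)$ for $i\geq0$. Divide $d_P$ and all heights by $y_0$, which does not affect (\ref{horo}). With $|x_i|=\max\{d_P(g_0,g_i),y_i,1\}$, formula (\ref{horo}) gives
$$y_i\asymp e^{-\tau}|x_i|^2\qquad(i\geq1).$$
The points with $2^k\leq|x_i|<2^{k+1}$ lie over a ball of radius $2^{k+1}$, at heights $\asymp e^{-\tau}4^k$. By Bass's estimate there are $\lesssim(e^\tau2^{-k})^a$ of them. So there are $\lesssim e^{a\tau}$ balls $B_i$ in all.

Let $\gamma\subset3B$ be a chain crossing $B$. Among the indices of the balls it meets, we can find a sequence without repetition in which consecutive $x_i$ are at bounded distance, and whose end indices $i,j$ satisfy $d(z_i,z_j)\geq r_0/2$. Then $d_X(x_i,x_j)=2\tau+O(1)$, so by (\ref{horo})
$$\max\{d_P(g_i,g_j),y_i,y_j\}\asymp e^\tau\sqrt{y_iy_j}\asymp|x_i|\,|x_j|.$$
Say $|x_i|\leq|x_j|$. The left side is at most $2|x_j|$, so $|x_i|\lesssim1$ and $y_i\asymp e^{-\tau}$. The left side is also $\gtrsim1$. For large $\tau$, the points $x_i$ and $x_j$ are therefore at distance $\gtrsim1$ in the metric $\max\{d_P(g,g'),|y-y'|\}$.

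In this metric, a step of the sequence that starts within distance $1$ of $x_i$ starts at height $\lesssim e^{-\tau}$, and so has length $\lesssim e^{-\tau}$. Thus $\gamma$ meets $\gtrsim e^\tau$ of the $B_i$. It crosses each of them, since its diameter is at least $r_0$. Lemma \ref{transfer} applies with $\rho_i\asymp e^{-\tau}$, and $\sum\rho_i^p\lesssim e^{(a-p)\tau}$ tends to $0$ as $\tau\to\infty$.
\end{proof}

For the other balls we need trees in $\Gamma$ over arbitrary chains. The next lemma lets a tree branch while staying close to $\Gamma$.

\begin{lemma}\label{branch}
There is $D_*$ such that for each $D\geq D_*$ there is $\kappa\in(0,1/100)$ with the following property. Let $\gamma$ be a finite sequence in $Z$ of diameter at least $r$, with steps at most $\kappa r$. Let $z\in\gamma$ satisfy $\depth(z,r)\leq D$. Then $\gamma\cap B(z,r/2)$ contains points $z',z''$ such that $d(z',z'')\geq r/10$ and both $\depth(z',\kappa r)$ and $\depth(z'',\kappa r)$ are at most $D_*$.
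\end{lemma}

\begin{proof}
The sequence reaches distance at least $r/2$ from $z$. So it has two segments of diameter at least $r/10$, one within distance $0.11r$ of $z$, and the other at distances between $0.29r$ and $0.41r$ from $z$. It suffices to find in each segment a point $y$ with $\depth(y,\kappa r)\leq D_*$.

Suppose that one segment has no such point. Along it, consecutive points $x(y,\kappa r)$ are at distance $O(1)$. If $D_*$ is large enough, they all lie in one horoball $H$ and satisfy $b_H(y,\kappa r)\geq1$. Hence $d(y,\xi_H)^2\leq h_H\kappa r$ along the segment.

The segment contains a point $y$ with $d(y,\xi_H)\geq\frac1{20}\max\{d(z,\xi_H),r\}$. If $d(z,\xi_H)\geq r$ any point will do, and otherwise we use that the diameter is at least $r/10$. By (\ref{bus}) we obtain $\frac1{400}\leq\kappa\,b_H(z,r)\lesssim\kappa e^{\eps D}$. This is false for small $\kappa$.
\end{proof}

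\begin{lemma}\label{shallow}
For all $\eta>0$ and $D$ there is $\theta\in(0,1/2)$ with the following property. If $B=B(z_0,r_0)$ has $\depth(z_0,r_0)\leq D$, and $\mathcal N$ is an $s$-net with $As\leq\theta r_0$, then
$$\Mod(B,\mathcal N)\leq\eta\,\sup\{\mu(s/r):\theta r_0\leq r\leq r_0/2\}.$$
\end{lemma}

\begin{proof}
Let $g_0\in\Gamma$ be nearest to $x(z_0,r_0)$. Choose $D'\geq D_*$, depending only on $D$, such that $\depth(z,r_0)\leq D'$ for all $z\in B$. Let $\kappa$ be given by Lemma \ref{branch} for $D'$. We shall choose an integer $\ell$, then $\delta\in(0,1/10)$, and then $\theta$, all independently of $B$. Put $S=\kappa^\ell r_0$, and require $\theta\leq\kappa^\ell$. We consider only chains that cross $B$ and stay in $3B$.

\smallskip
\emph{Step 1: a tree over each chain.} Given such a chain $\gamma$, start at a point of $\gamma\cap B$ and apply Lemma \ref{branch} repeatedly. This gives a binary tree of height $\ell$, whose vertices at level $j\geq1$ are points $z\in\gamma$ with $\depth(z,\kappa^jr_0)\leq D_*$. All descendants of a vertex at level $j$ are within $\kappa^jr_0$ of it, and its two children are at least $\kappa^jr_0/10$ apart. As $\kappa<1/100$, the $2^j$ vertices at level $j$ are $\kappa^jr_0$-separated.

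Label the root by $1$. Label a vertex $z$ at level $j\geq1$ by $g_0^{-1}g$, where $g\in\Gamma$ is nearest to $x(z,\kappa^jr_0)$. By (\ref{dist}) and doubling, each label occurs $O(1)$ times on each level. Adjacent labels are at a distance in $X$ bounded in terms of $D$. Since $\Gamma$ acts properly, the same holds in $\Gamma$.

The labels along a uniformly random branch thus satisfy the hypotheses of Lemma \ref{tree}, with $L$ depending only on $D$. We take $\ell\geq\ell_0$. Then the images under $F$ of the labels of the leaves form a set of $\sigma$-diameter at least $c$, where \emph{$c>0$ depends on $D$ but not on $\ell$}.

\smallskip
\emph{Step 2: a cover adapted to the horoballs.} By (\ref{bus}) there is $C_*\geq1$ such that $\depth(z,r)\leq D_*$ implies $b_H(z,r)<C_*$ for all $H$. Let $\mathcal H$ be the finite set of horoballs with $h_H\geq C_*S$, and put
$$\varrho(z)=\frac1{100}\min\Big\{S,\ \min_{H\in\mathcal H}\frac{d(z,\xi_H)^2}{h_H}\Big\}.$$
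The function $u\mapsto\min\{S,u^2/h\}$ is $2$-Lipschitz when $h\geq S$, so $\varrho$ is $\frac1{50}$-Lipschitz. It has two further properties.

(a) \emph{If $\varrho(z)>0$, then $\depth(z,\varrho(z))=O(1)$.} Put $r=100\varrho(z)$. If $r=S$, then $b_H(z,r)\leq1$ for $H\in\mathcal H$, and $b_H(z,r)\leq h_H/S<C_*$ for the other horoballs. If $r<S$, then $r=d(z,\xi_H)^2/h_H<h_H$ for some $H\in\mathcal H$. This forces $r<d(z,\xi_H)$, so $b_H(z,r)=1$. In both cases (\ref{bus}) and (\ref{dist}) give the claim.

(b) \emph{If $\depth(z,S)\leq D_*$, then $\varrho(z)\asymp S$.} For $H\in\mathcal H$ we have $b_H(z,S)<C_*\leq h_H/S$. Hence $d(z,\xi_H)>S$, and then $d(z,\xi_H)^2/h_H>S/C_*$.

Call $H\in\mathcal H$ \emph{relevant} if $d(z,\xi_H)^2<h_HS$ for some $z\in3B$. Only relevant horoballs affect $\varrho$ on $3B$. For such $H$ and $z$ we have $b_H(z,S)\geq1$, so $x(z,S)$ is within bounded distance of $H$. Thus $d_X(g_0,H)$ is bounded in terms of $D$ and $\ell$. It follows that the number of relevant horoballs is at most some $m=m(D,\ell)\geq1$.

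Let $Z'$ be the set of $z\in3B$ with $d(z,\xi_H)\geq\delta r_0$ for all relevant $H$. For such $z$ and $H$ we have $\max\{d(z_0,\xi_H),r_0\}\leq4d(z,\xi_H)/\delta$. Together with $b_H(z_0,r_0)\lesssim e^{\eps D}$, this gives
$$d(z,\xi_H)^2/h_H\gtrsim\delta^2e^{-\eps D}r_0.$$
So $\varrho\geq\theta r_0$ on $Z'$, provided that $\theta$ is small enough in terms of $D$, $\ell$ and $\delta$.

By the $5r$-covering lemma, $Z'$ is covered by finitely many balls $B_i=B(z_i,\varrho(z_i))$, $i\geq1$, centred in $Z'$, such that the $\frac15B_i$ are disjoint. Since $\varrho$ is $\frac1{50}$-Lipschitz, balls $3B_i$ that meet have comparable radii. By doubling, the $3B_i$ have bounded overlap.

Let $g_i\in\Gamma$ be nearest to $x(z_i,\varrho(z_i))$, and put $t_i=t(g_0^{-1}g_i)$. By (a) and (\ref{dist}), the fibres of $i\mapsto g_i$ have $O(1)$ elements, and
$$d_\Gamma(g_0,g_i)\geq d_X(g_0,g_i)\geq R_\ell:=\eps^{-1}\ell\log(1/\kappa)-D-O(1).$$
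Consequently
\begin{equation}\label{tail}
\sum_it_i^p\lesssim\sum_{d_\Gamma(1,g)\geq R_\ell}t(g)^p,
\end{equation}
with a constant independent of $\ell$ and $\delta$. The right side tends to $0$ as $\ell\to\infty$.

\smallskip
\emph{Step 3: chains contained in $Z'$.} Let $\gamma$ be such a chain, and let $J$ be the set of indices of the balls it meets. It crosses all these balls. Its steps are at most $\theta r_0$. So if two consecutive points lie in $B_i$ and $B_j$, or if one point lies in both, then $3B_i$ meets $3B_j$, and $d_\Gamma(g_i,g_j)=O(1)$. By (\ref{lip}), the set $\{F(g_0^{-1}g_i):i\in J\}$ has $\sigma$-diameter $\lesssim\sum_{i\in J}t_i$.

Each leaf of the tree over $\gamma$ lies in some $B_i$ with $i\in J$. By (b), its label is within bounded distance of $g_0^{-1}g_i$, so their images under $F$ are at $\sigma$-distance $\lesssim t_i$. Step 1 now gives
$$c\lesssim\sum_{i\in J}t_i.$$
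Thus Lemma \ref{transfer} applies with $\rho_i\asymp t_i/c$. By (\ref{tail}) we can fix $\ell$, depending only on $D$ and $\eta$, so that the chains in $Z'$ have modulus at most $\eta/2$ times the supremum in the statement.

\smallskip
\emph{Step 4: the remaining chains.} Each remaining chain meets, and hence crosses, a ball $B(\xi_H,\delta r_0)$ with $H$ relevant. Let $D''$ and $\lambda$ be given by Lemma \ref{deep} for $\eta/(2m)$. We have
$$b_H(\xi_H,\delta r_0)=h_H/(\delta r_0)\geq\kappa^\ell/\delta.$$
By (\ref{bus}) we can fix $\delta$ so small that $\depth(\xi_H,\delta r_0)\geq D''$. Finally we fix $\theta\leq\lambda\delta$, small enough for Steps 1 and 2. By Lemma \ref{deep} and subadditivity, the remaining chains have modulus at most $\frac\eta2\mu(s/(\lambda\delta r_0))$. Adding the bound of Step 3 proves the lemma.
\end{proof}

\begin{proof}{\it (of Proposition \ref{key})}
Apply Lemma \ref{deep} with $\eta=1/2$. Then apply Lemma \ref{shallow} with $\eta=1/2$ and the resulting $D$. Decreasing $\theta$ so that $\theta\leq\lambda$, we obtain
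$$\mu(u)\leq\tfrac12\sup\{\mu(u'):2u\leq u'\leq u/\theta\}\qquad\text{for }u\leq\theta/A.$$
The function $\mu$ is bounded on $[\theta/A,1/A]$. By induction on $k$, it has the same bound on $[2^{-k}\theta/A,1/A]$. So $\limsup_{u\to0}\mu(u)$ is finite. It is also at most half of itself, and is therefore $0$. As $A$ was arbitrary, Theorem \ref{carrasco} gives $\Cdim Z\leq p$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{mono}}

\begin{proof}{\it (of Theorem \ref{mono})}
Let $p>\max\{1,\Cdim\partial Y\}$. Choose $W$ quasisymmetric to $\partial Y$, of diameter at most $1$, with $\dim_AW<p$. Composing the given map with the quasi-isometry of Theorem \ref{cone} yields a regular map $F:\Gamma\to\Con(W)$. By (\ref{sum}) with $r=1$, the sum $\sum t(g)^p$ is finite. By Lemma \ref{degree}, every parabolic subgroup has degree less than $p$. Proposition \ref{key} gives $\Cdim\partial\Gamma\leq p$.
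\end{proof}

\begin{proof}{\it (of Theorem \ref{main})}
Assertion (i) is Theorem \ref{mono} for $Y=\HH^n$, whose boundary has Assouad dimension $n-1\geq1$.

For (ii), put $N=n-1$. Choose a metric $d'$ on $\partial\Gamma$ which is quasisymmetric to the visual metric and has Assouad dimension less than $N$. Its Nagata dimension is $\nu$. For $\alpha$ close to $1$, Theorem \ref{assouad} embeds $(\partial\Gamma,(d')^\alpha)$ in $\R^N$ by a bi-Lipschitz map. Its image $W$, rescaled to have diameter at most $1$, is quasisymmetric to $\partial\Gamma$.

By Theorem \ref{cone}, $X$ is quasi-isometric to $\Con(W)$, which embeds quasi-isometrically in $\HH^{N+1}$. Since $\Gamma$ acts properly on $X$, the inclusion $\Gamma\to X$ is a coarse embedding.
\end{proof}

\begin{proof}{\it (of Corollary \ref{cor})}
(a) The first assertion is Theorem \ref{mono} with $Y$ equal to Bowditch's space for $\Gamma'$. For hyperbolic groups it remains to treat the case $\Cdim\partial\Gamma'<1$. Then $\partial\Gamma'$ has topological dimension $0$. The asymptotic dimension of an infinite hyperbolic group exceeds the dimension of its boundary by one \cite{BL}, and it is monotone under coarse embeddings. So $\partial\Gamma$ has dimension $0$, and $\Gamma$ is virtually free. Its boundary is quasisymmetric to a doubling ultrametric space. Large powers of that ultrametric show that $\Cdim\partial\Gamma=0$.

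(b) Polar coordinates about a point $x$ give a quasi-isometry $\HH^n\to\Con(S^{n-1})$ whose second coordinate is $e^{-d(x,\cdot)}$. The orbit map is regular, and $\sum t(g)^p=\sum e^{-p\,d(x,gx)}$ is finite for $p>\delta$. Proposition \ref{key} applies to every $p>\max\{1,\delta\}$.
\end{proof}

\end{document}
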